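\documentclass[a4paper,12pt]{article}

\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{cite}
\usepackage[linktocpage,colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remk}[theo]{Remark}
\newtheorem{expl}[theo]{Example}

\DeclareMathOperator{\Tr}{Tr}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\E}{\mathbb E}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\floor}[1]{\lfloor #1\rfloor}

\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\textnormal{(\alph*)}},ref={(\alph*)},leftmargin=*}

\begin{document}

\title{Automatic continuity of translation-invariant\\ linear forms on compact groups}
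\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the compact groups $G$ for which every left-translation-invariant linear form on $L^p(G)$, $1<p<\infty$, is continuous. They are exactly those whose group of connected components is topologically finitely generated. The positive results of Meisters and Schmidt, Johnson, Bourgain, and Rosenblatt require $G$ to be abelian or to have a spectral gap, and neither assumption is made here. For connected groups we also show that every function of mean zero in $L^2(G)$ is a sum of three differences $g-g(a^{-1}\cdot)$, and that $\floor{p/(p-1)}+1$ differences suffice in $L^p(G)$ for $1<p\leq 2$. These numbers are optimal whenever $G$ has a nontrivial character. The proofs rest on heat trace estimates for random translations which are uniform over all nontrivial irreducible representations.
\end{abstract}

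\tableofcontents

\paragraph*{Notations}

Topological groups are Hausdorff, functions are complex-valued, and measures on compact spaces are Radon measures. A compact group $G$ carries its Haar probability measure. Its identity component is $G^0$, and $d(G)\in\{0,1,2,\dotsc,\infty\}$ is the least number of elements generating a dense subgroup of the profinite group $G/G^0$. We write $\mathbb T=\mathbb R/\mathbb Z$. The free group of rank $n$ is $F_n$, and $w(a)$ is the value of a word $w\in F_n$ at $a\in G^n$.

For $p\in(1,\infty)$ we set $p'=p/(p-1)$ and $p^\ast=\max(p,p')$. The space of functions in $L^p(G)$ with integral zero is $L^p_0(G)$. Left translations are written $(\lambda(a)f)(x)=f(a^{-1}x)$. Representations are strongly continuous and unitary, and $\widehat G_\ast$ is the set of classes of nontrivial irreducible representations of $G$. A character is a one-dimensional representation.

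On a finite-dimensional Hilbert space $V$, $\Tr$ is the trace, $\tau=\Tr/\dim V$ is the normalized trace, and $\norm{Y}_\tau=\tau(Y^\ast Y)^{1/2}$. Scalars are identified with multiples of the identity, and self-adjoint operators are ordered by their quadratic forms.

\section{Introduction}
\label{SecIntro}

Our subject is the difference equation
\begin{equation}
\label{MainEq}
f=\sum_{j=1}^n\bigl(g_j-\lambda(a_j)g_j\bigr)
\end{equation}
on a compact group $G$. The function $f\in L^p_0(G)$ is given, with $1<p<\infty$, and both the translations $a_1,\dotsc,a_n\in G$ and the functions $g_1,\dotsc,g_n\in L^p(G)$ are unknown.

Equation \eqref{MainEq} comes from a uniqueness question for the Haar integral. Call a linear form $\Lambda$ on $L^p(G)$ \emph{invariant} if $\Lambda\circ\lambda(a)=\Lambda$ for all $a\in G$. A continuous invariant form is a multiple of the integral. Continuity is automatic if and only if \eqref{MainEq} can be solved, for some $n$, for every $f\in L^p_0(G)$. The problem of deciding on which groups and function spaces this happens goes back to Meisters; see his survey \cite{Meisters1983} and the monograph \cite{Nillsen1994}.

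The abelian case is classical. Meisters and Schmidt \cite{MeistersSchmidt} proved that $n=3$ suffices in $L^2(G)$ when $G$ is connected and abelian. Meisters \cite{Meisters1973} found discontinuous invariant forms on $L^2$ of the Cantor group. Johnson \cite{Johnson} then proved the ``translation invariant form conjecture'': for compact abelian $G$, all invariant forms on $L^2(G)$ are continuous if and only if $d(G)<\infty$. Bourgain \cite{Bourgain} extended automatic continuity on connected metrizable abelian groups to all $p\in(1,\infty)$, and, as far as we know, an $L^p$ version of Johnson's theorem is due to W.~L.~Lo. The endpoints $p=1$ and $p=\infty$ have to be excluded, already on the circle (see \cite{Saeki} and its references). Generalized differences on abelian groups are treated in \cite{Nillsen2015}.

For non-abelian groups, the available method uses a \emph{spectral gap}. This is a single tuple $a\in G^n$ for which
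\[
\Delta(a)=\sum_{j=1}^n\bigl(2-\lambda(a_j)-\lambda(a_j^{-1})\bigr)
\]
is invertible on $L^2_0(G)$. Rosenblatt \cite{Rosenblatt} showed that a spectral gap implies automatic continuity on $L^p(G)$, which covers many classical matrix groups; see also \cite{Nillsen1991}. A spectral gap is a strong requirement. It fails for $\mathrm U(2)$, for $\SU(2)^{\mathbb N}$, and for free profinite groups (Example~\ref{ExplNoGap}). On such groups the translations in \eqref{MainEq} have to depend on $f$.

To our knowledge, no criterion valid for all compact groups was known, even for $p=2$. We prove that the abelian answer holds in general: for every compact group $G$ and every $p\in(1,\infty)$, \emph{all invariant forms on $L^p(G)$ are continuous if and only if $d(G)<\infty$} (Theorem~\ref{TheoMain}). Together with the results of Woodward \cite{Woodward} and Willis \cite{Willis} on noncompact groups, this settles the problem for all $\sigma$-compact locally compact groups (Corollary~\ref{CoroLC}). We also prove that the theorem of Meisters and Schmidt holds on every compact connected group with the same number $n=3$, and we find the optimal number for $1<p\leq2$ (Theorem~\ref{TheoConnected}).

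As in \cite{MeistersSchmidt,Bourgain}, the translations are chosen at random, and, as in \cite{Bourgain}, we pass from $L^2$ to $L^p$ by interpolation. On an abelian group, $\Delta(a)$ acts on each character by a scalar whose law is explicit. In general it acts by matrices of unbounded size, and the difficulty is to control their small eigenvalues uniformly. We do not estimate the lowest eigenvalue. We show that the expected normalized trace of $e^{-t\Delta(a)}$ decays like a power of $t$, with the same bound in all nontrivial irreducible representations.

This decay comes from two differential inequalities. For connected groups we integrate by parts on the group. The resulting error term is small because a principal $\SU(2)$ subgroup acts on a simple Lie algebra with irreducible components of dimension at least three and almost no multiplicity. For finite quotients, integration by parts is replaced by the Poincar\'e inequality for Nielsen moves, that is, by property~(T) of $\mathrm{Aut}(F_n)$, which is due to Kaluba, Kielak, Nowak, and Ozawa \cite{KNO,KKN}. The link between this property and random generating tuples was pointed out by Lubotzky and Pak \cite{LubotzkyPak}. The action of $\mathrm{Aut}(F_n)$ was applied to spectral gaps in compact groups by Fisher \cite{Fisher}.

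Section~\ref{SecPrelim} contains the elementary reductions and shows how a heat trace estimate solves \eqref{MainEq}. Connected groups are treated in Section~\ref{SecConnected} and finite groups in Section~\ref{SecFinite}. The two cases are combined in Section~\ref{SecMain}, and Section~\ref{SecConclusion} lists the remaining quantitative questions. The appendix collects some standard inequalities.

\section{Definitions and preliminary results}
\label{SecPrelim}

Throughout this section, $G$ is a compact group and $p\in(1,\infty)$.

\subsection{Invariant forms and sums of differences}

The arguments of this subsection are of a standard kind (cf.\ \cite{Meisters1983,Nillsen1994}).

\begin{defi}
We denote by $n_p(G)\in\{0,1,2,\dotsc,\infty\}$ the least $n$ such that \eqref{MainEq} has a solution for every $f\in L^p_0(G)$. For $n\geq 1$ and $M>0$, we denote by $E_{n,M}\subset L^p_0(G)$ the set of all $f$ for which \eqref{MainEq} has a solution with $\max_j\norm{g_j}_p\leq M$.
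\end{defi}

\begin{lemm}
\label{LemmClosed}
Each set $E_{n,M}$ is closed in $L^p_0(G)$.
\end{lemm}

\begin{proof}
Let $B$ be the closed ball of radius $M$ in $L^p(G)$, which is weakly compact. For $\varphi\in L^{p'}(G)$, the map $a\mapsto\lambda(a^{-1})\varphi$ is norm continuous. Hence $(a,g)\mapsto\lambda(a)g$ is continuous from $G\times B$ to $B$ when $B$ has the weak topology. Thus $E_{n,M}$ is a continuous image of $G^n\times B^n$, and so it is weakly compact.
\end{proof}

\begin{prop}
\label{PropBaire}
All invariant forms on $L^p(G)$ are continuous if and only if $n_p(G)<\infty$.
\end{prop}

\begin{proof}
The invariant forms are those vanishing on the subspace $\mathcal D=\bigcup_nE_{n,n}$ of $L^p_0(G)$. A continuous invariant form is given by an invariant, hence constant, element of $L^{p'}(G)$. So the continuous invariant forms are exactly the linear forms vanishing on $L^p_0(G)$, and all invariant forms are continuous if and only if $\mathcal D=L^p_0(G)$. This equality holds if $n_p(G)<\infty$. Conversely, if it holds, then some $E_{n,n}$ has an interior point in $L^p_0(G)$ by Baire's theorem. Then $E_{n,n}-E_{n,n}$ is a neighborhood of $0$, and $n_p(G)\leq 2n$ by homogeneity.
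\end{proof}

\begin{lemm}
\label{LemmQuotient}
For every closed normal subgroup $N$ of $G$, one has $n_p(G/N)\leq n_p(G)$. Moreover, $d(G)\leq n_p(G)$.
\end{lemm}

\begin{proof}
Averaging over the cosets of $N$ is a projection of $L^p(G)$ onto $L^p(G/N)$ that commutes with left translations. Applying it to \eqref{MainEq} gives the first assertion.

Suppose that $n=n_p(G)$ is finite, and let $Q=G/N$ with $N$ open and normal. Then $L^p_0(Q)$ is the union of the finitely many subspaces $\sum_j(1-\lambda(a_j))L^p(Q)$, $a\in Q^n$, so it is equal to one of them. Every function in that subspace has sum zero over the subgroup generated by $a_1,\dotsc,a_n$, which forces this subgroup to be $Q$. The set of tuples in $G^n$ generating $G$ modulo $N$ is therefore nonempty. These sets are closed and have the finite intersection property. A tuple belonging to all of them generates a dense subgroup of $G/G^0$.
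\end{proof}

\subsection{Random translations and heat traces}

For a representation $\rho$ of $G$, $x\in G$, and $a\in G^n$, set
\[
\Delta_\rho(x)=(1-\rho(x))^\ast(1-\rho(x))=2-\rho(x)-\rho(x^{-1}),\qquad
\Delta_\rho(a)=\sum_{j=1}^n\Delta_\rho(a_j).
\]
We keep the notation $\Delta(a)$ for the corresponding operator on the spaces $L^r(G)$. Expanding the exponential series gives, for $t\geq0$,
\begin{equation}
\label{EqWords}
e^{-t\Delta_\rho(a)}=e^{-2nt}\sum_{k\geq0}\frac{t^k}{k!}\Bigl(\sum_{j=1}^n\bigl(\rho(a_j)+\rho(a_j^{-1})\bigr)\Bigr)^k=\sum_{w\in F_n}\mu_t(w)\rho(w(a)),
\end{equation}
where $\mu_t$ is a probability measure on $F_n$ which does not depend on $G$, $\rho$, or $a$. The same formula shows that $e^{-t\Delta(a)}$ is a positivity preserving contraction of $L^r(G)$ for every $r\in[1,\infty]$.

\begin{defi}
Let $\nu$ be a probability measure on $G^n$. Its \emph{heat trace} in a finite-dimensional representation $\rho$ is
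\[
h_{\nu,\rho}(t)=\int_{G^n}\tau\bigl(e^{-t\Delta_\rho(a)}\bigr)\,d\nu(a)\in(0,1].
\]
We say that $\nu$ \emph{has exponent $q$} if there is $C>0$ such that $h_{\nu,\rho}(t)\leq Ct^{-q}$ for all $t\geq1$ and all $\rho\in\widehat G_\ast$. We say that $\nu$ is \emph{central} if it is invariant under simultaneous conjugation of the $n$ coordinates.
\end{defi}

Averaging $\nu$ over its conjugates makes it central without changing its heat traces. If $\nu$ has exponent $q$, so does its image in $(G/N)^n$ for every closed normal subgroup $N$.

\begin{lemm}
\label{LemmProduct}
Let $\nu$ be a central probability measure on $G^n$ and let $\rho$ be irreducible. Then
\begin{equation}
\label{EqSchur}
\int_{G^n}e^{-t\Delta_\rho(a)}\,d\nu(a)=h_{\nu,\rho}(t),
\end{equation}
and $h_{\nu'\otimes\nu,\rho}\leq h_{\nu',\rho}\,h_{\nu,\rho}$ for every probability measure $\nu'$ on $G^{n'}$.
\end{lemm}

\begin{proof}
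The left-hand side of \eqref{EqSchur} commutes with $\rho(G)$, so it is a scalar, equal to its normalized trace. The Golden--Thompson inequality \cite[Section IX.3]{Bhatia} gives $\tau(e^{-t\Delta_\rho(a')-t\Delta_\rho(a)})\leq\tau(e^{-t\Delta_\rho(a')}e^{-t\Delta_\rho(a)})$. Integrate first in $a$, using \eqref{EqSchur}, and then in $a'$.
\end{proof}

The following proposition reduces \eqref{MainEq} to the construction of measures with a large exponent.

\begin{prop}
\label{PropTransfer}
If $G^n$ carries a probability measure with exponent $q>\max(p'/2,p-1)$, then $n_p(G)\leq n$.
\end{prop}

\begin{proof}
Fix $f\in L^p_0(G)$. It is the limit of a sequence of finite linear combinations of matrix coefficients. Dividing $G$ by the intersection of the kernels of the countably many representations involved, we may assume that $G$ is metrizable. We may also assume that the measure, denoted by $\nu$, is central. Below, $C$ denotes constants independent of $t$ and $a$.

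For $t\geq1/2$, let $U_t$ be the linear map sending a function $u$ on $G$ to the function
\[
(U_tu)(a,x)=\Bigl(e^{-t\Delta(a)}\Bigl(u-\int_Gu\Bigr)\Bigr)(x)
\]
on $G^n\times G$. By \eqref{EqWords}, $U_t$ has norm at most $2$ from $L^r(G)$ to $L^r(\nu\otimes dx)$ for $r=1$ and $r=\infty$. The space $L^2_0(G)$ is an orthogonal sum of nontrivial irreducible representations, so \eqref{EqSchur} gives
\[
\norm{U_tu}_2^2\leq\sup_{\rho\in\widehat G_\ast}h_{\nu,\rho}(2t)\,\norm{u}_2^2\leq Ct^{-q}\norm{u}_2^2.
\]
By the Riesz--Thorin theorem, the norm of $U_t$ on $L^p$ is at most $Ct^{-q/p^\ast}$. In particular,
\begin{equation}
\label{EqDecayLp}
\int_{G^n}\norm{e^{-t\Delta(a)}f}_p\,d\nu(a)\leq Ct^{-q/p^\ast}.
\end{equation}
Write $e^{-t\Delta(a)}=e^{-t\Delta(a)/2}e^{-t\Delta(a)/2}$. Lemma~\ref{LemmGradient} and \eqref{EqDecayLp} yield, for $t\geq1$,
\[
\int_{G^n}\norm{(1-\lambda(a_j^{-1}))e^{-t\Delta(a)}f}_p\,d\nu(a)\leq Ct^{-\beta},\qquad\beta=\frac1{\max(p,2)}+\frac q{p^\ast}.
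\]
The assumption on $q$ means exactly that $\beta>1$. Hence, for $\nu$-almost every $a$, the integrals
\[
g_j=\int_0^\infty(1-\lambda(a_j^{-1}))e^{-t\Delta(a)}f\,dt,\qquad 1\leq j\leq n,
\]
converge absolutely in $L^p(G)$. Since $\norm{e^{-t\Delta(a)}f}_p$ is nonincreasing in $t$, \eqref{EqDecayLp} also shows that it tends to $0$ for $\nu$-almost every $a$. For a tuple with both properties,
\[
\sum_{j=1}^n(1-\lambda(a_j))g_j=\int_0^\infty\Delta(a)e^{-t\Delta(a)}f\,dt=f.\qedhere
\]
\end{proof}

\section{Sums of differences on connected groups}
\label{SecConnected}

For connected groups we obtain a bound on $n_p(G)$ that does not depend on the group.

\begin{theo}
\label{TheoConnected}
Let $G$ be a compact connected group and $p\in(1,\infty)$.
\begin{enumerate}
\item\label{ConnUpper} For every $n\geq3$, $G^n$ carries a probability measure with exponent $n/2$. Consequently,
\[
n_p(G)\leq\floor{\max(p',2p-2)}+1,
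\]
and in particular $n_2(G)\leq3$.
\item\label{ConnLower} If $p\leq2$ and $G$ has a nontrivial character, then $n_p(G)=\floor{p'}+1$.
\end{enumerate}
\end{theo}

\begin{remk}
For $p=2$, the proof of Proposition~\ref{PropTransfer} needs no interpolation and applies to any orthogonal sum of nontrivial irreducible representations. Thus, if $\rho$ is a representation of a compact connected group without nonzero fixed vectors, then every vector is a sum of three vectors of the form $v-\rho(a)v$.
\end{remk}

\subsection{Choice of the random translations}

We use three known results.

\emph{Structure of connected groups} \cite[Theorem 9.24]{HofmannMorris}. Every compact connected group is a quotient of a product $A\times S$, where $A$ is compact, connected, and abelian, and $S=\prod_{i\in I}S_i$ is a product of simply connected compact Lie groups with simple Lie algebras. Since exponents pass to quotients, we assume in the proof of \ref{ConnUpper} that $G=A\times S$.

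\emph{Principal subgroups} \cite{Kostant}. For each $i$ there is a homomorphism $\iota_i:\SU(2)\to S_i$ under which the Lie algebra $\mathfrak s_i$ of $S_i$ splits into absolutely irreducible real representations of dimensions $2m_k+1$, where the $m_k\geq1$ are the exponents of the root system. These exponents are pairwise distinct, except in type $D_r$ with $r\geq4$ even, where $r-1$ occurs twice. As $2/7<1/3$, it follows that
\begin{equation}
\label{EqMultiplicity}
\text{for every $\ell\geq1$, at most $\ell/3$ of the summands of $\mathfrak s_i$ have dimension $\ell$.}
\end{equation}
We let $\iota=(\iota_i)_{i\in I}:\SU(2)\to S$ and $H=\iota(\SU(2))$.

\emph{Spectral gap in $\SU(2)$} \cite{BourgainGamburd}. There are $s_1,s_2\in\SU(2)$ and $\kappa>0$ such that
\begin{equation}
\label{EqGap}
\Delta_\rho(s_1)+\Delta_\rho(s_2)\geq\kappa\qquad\text{for every nontrivial irreducible representation $\rho$ of $\SU(2)$.}
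\end{equation}
Any two matrices with algebraic entries generating a free group of rank two will do.

Fix $n\geq3$ and put $m=n-2$. Let $z_1,\dotsc,z_n\in A$ and $b_1,\dotsc,b_m\in S$ be independent and Haar distributed. We define $\nu$ as the law of the tuple
\begin{equation}
\label{EqTuple}
a_1=(z_1,\iota(s_1)),\qquad a_2=(z_2,\iota(s_2)),\qquad a_{j+2}=(z_{j+2},b_j)\quad(1\leq j\leq m),
\end{equation}
and write $\E$ for the corresponding expectation.

\subsection{A differential inequality for the semisimple part}
\label{SecSemisimple}

In this subsection, $\rho\in\widehat G_\ast$ acts on a space $V$ and is trivial on $A$. The factors $S_i$ generate a dense subgroup of $S$, so $\rho$ is nontrivial on one of them. Let $\mathfrak s$ be the Lie algebra of that factor, with an $\mathrm{Ad}$-invariant inner product and an orthonormal basis $(e_\alpha)$. The operators $X_\alpha=d\rho(e_\alpha)$ are skew-adjoint. For an operator $Y$ on $V$, set
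\[
\Phi(Y)=\sum_\alpha X_\alpha YX_\alpha^\ast=\sum_\alpha X_\alpha^\ast YX_\alpha.
\]
This does not depend on the orthonormal basis, and therefore
\begin{equation}
\label{EqEquivariance}
\Phi\bigl(\rho(x)Y\rho(x)^\ast\bigr)=\rho(x)\Phi(Y)\rho(x)^\ast,\qquad x\in G.
\end{equation}
By Schur's lemma, $\Phi(1)$ is a positive scalar. We rescale the inner product so that
\begin{equation}
\label{EqCasimir}
\sum_\alpha X_\alpha^\ast X_\alpha=-\sum_\alpha X_\alpha^2=1.
\end{equation}
Let $V_0$ be the space of $H$-fixed vectors and $P$ the orthogonal projection onto it.

\begin{lemm}
\label{LemmThird}
One has $\Phi(P)\leq\frac13(1-P)$.
\end{lemm}

\begin{proof}
Decompose $\mathfrak s$ orthogonally into irreducible $\SU(2)$-summands and take a basis adapted to this decomposition. Let $W$ be one summand, of dimension $\ell$, and let $X_1,\dotsc,X_\ell$ correspond to its basis vectors. For $u,v\in V_0$, the bilinear form $(x,y)\mapsto\langle d\rho(x)u,d\rho(y)v\rangle$ on $W$ is $\SU(2)$-invariant. By absolute irreducibility it is a complex multiple of the inner product. Hence $PX_r^\ast X_sP=\delta_{rs}B$ for an operator $B\geq0$, and $\ell B\leq1$ by \eqref{EqCasimir}.

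Define $J:V_0^\ell\to V$ by $J(v_1,\dotsc,v_\ell)=\sum_rX_rv_r$. We have just shown that $J^\ast J\leq1/\ell$. The range of $J$ is the image of the equivariant map $W\otimes V_0\to V$, $x\otimes v\mapsto d\rho(x)v$. It therefore lies in the isotypic component of the $\ell$-dimensional irreducible representation of $\SU(2)$. If $P_\ell$ denotes the projection onto that component, then
\[
\sum_{r=1}^\ell X_rPX_r^\ast=JJ^\ast\leq\frac1\ell P_\ell.
\]
Summing over all $W$ and using \eqref{EqMultiplicity}, we get $\Phi(P)\leq\frac13\sum_{\ell\geq3}P_\ell\leq\frac13(1-P)$.
\end{proof}

For $b\in S^m$, consider the nonnegative operators
\[
D_j=P\Delta_\rho(b_j)P,\qquad D=\sum_{j=1}^mD_j,
\]
regarded as operators on $V_0$.

\begin{lemm}
\label{LemmCompressed}
For every $t\geq0$, one has $\E\Tr_{V_0}e^{-tD}\leq(1+4t/3)^{-3m/2}\dim V_0$.
\end{lemm}

\begin{proof}
Let $\partial_{j\alpha}$ denote differentiation along the flow $b_j\mapsto\exp(ue_\alpha)b_j$ on $S^m$, and put $Z_{j\alpha}=PX_\alpha\rho(b_j)P$. Then $\partial_{j\alpha}D=-(Z_{j\alpha}+Z_{j\alpha}^\ast)$ and, by \eqref{EqCasimir},
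\begin{equation}
\label{EqDrift}
\sum_{j,\alpha}\partial_{j\alpha}^2D=\sum_{j=1}^mP\bigl(\rho(b_j)+\rho(b_j)^\ast\bigr)P=2m-D.
\end{equation}
By the definition of $\Phi$ and by \eqref{EqEquivariance},
\[
\sum_\alpha Z_{j\alpha}^\ast Z_{j\alpha}=P\rho(b_j)^\ast\Phi(P)\rho(b_j)P,\qquad
\sum_\alpha Z_{j\alpha}Z_{j\alpha}^\ast=P\rho(b_j)\Phi(P)\rho(b_j)^\ast P.
\]
For $v\in V_0$ we have
\[
\norm{(1-P)\rho(b_j^{\pm1})v}^2=\norm{(1-P)(\rho(b_j^{\pm1})-1)v}^2\leq\langle D_jv,v\rangle.
\]
So Lemma~\ref{LemmThird} bounds each of the two sums above by $D_j/3$. Since $(Z+Z^\ast)^2\leq2Z^\ast Z+2ZZ^\ast$ for every operator $Z$, we obtain
\begin{equation}
\label{EqCarre}
\sum_{j,\alpha}(\partial_{j\alpha}D)^2\leq\frac43D.
\end{equation}

Set $y(t)=\E\Tr_{V_0}e^{-tD}$, so that $y'(t)=-\E\Tr_{V_0}(De^{-tD})$. The flows preserve Haar measure, so $\E\,\partial_{j\alpha}^2\Tr_{V_0}e^{-tD}=0$. Summing over $j$ and $\alpha$ and using Lemma~\ref{LemmMatrix}\ref{MatSecond}, \eqref{EqDrift}, and \eqref{EqCarre}, we find
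\[
0\leq\E\Tr_{V_0}\Bigl[\Bigl(\frac43t^2D-t(2m-D)\Bigr)e^{-tD}\Bigr]=-t\Bigl[\Bigl(1+\frac43t\Bigr)y'(t)+2m\,y(t)\Bigr].
\]
Thus $(1+4t/3)^{3m/2}y(t)$ is nonincreasing, and its value at $0$ is $\dim V_0$.
\end{proof}

\subsection{\texorpdfstring{Proof of Theorem~\ref{TheoConnected}\ref{ConnUpper}}{Proof of Theorem 3.1(a)}}

We show that the law $\nu$ of \eqref{EqTuple} has exponent $n/2$. Let $\rho\in\widehat G_\ast$ and $t\geq1$. The central subgroup $A$ acts through a character $\chi$.

Suppose first that $\chi$ is nontrivial. Since $A$ is connected, the variables $\chi(z_j)$ are independent and uniform on the unit circle. Hence $\E\rho(w(a))=0$ unless $w$ lies in the commutator subgroup $[F_n,F_n]$. Applying \eqref{EqWords} to $\rho$, and then to the standard character of $\mathbb T$, we get
\[
h_{\nu,\rho}(t)\leq\mu_t([F_n,F_n])=\Bigl(\int_{-1/2}^{1/2}e^{-4t\sin^2\pi\theta}\,d\theta\Bigr)^n\leq t^{-n/2}.
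\]

Suppose now that $\chi$ is trivial, and use the notation of Section~\ref{SecSemisimple}. For $v\in V$, write $v_0=Pv$ and $v_1=v-v_0$. By \eqref{EqGap},
\[
\langle\Delta_\rho(a)v,v\rangle\geq\kappa\norm{v_1}^2+\sum_{j=1}^m\norm{(1-\rho(b_j))v}^2.
\]
The triangle inequality gives
\[
\langle Dv_0,v_0\rangle+\norm{v_1}^2\leq2\sum_{j=1}^m\norm{(1-\rho(b_j))v}^2+(8m+1)\norm{v_1}^2.
\]
Hence $\Delta_\rho(a)\geq c\,(D\oplus1)$ on $V_0\oplus V_0^\perp$, with $c=\min\bigl(1/2,\kappa/(8m+1)\bigr)$. By the min-max principle and Lemma~\ref{LemmCompressed},
\[
h_{\nu,\rho}(t)\leq(1+4ct/3)^{-3m/2}+e^{-ct}.
\]
Since $3m=3(n-2)\geq n$, the right-hand side is at most $Ct^{-n/2}$, where $C$ depends only on $n$.

So $\nu$ has exponent $n/2$. The integer $n=\floor{\max(p',2p-2)}+1$ is at least $3$ and satisfies $n/2>\max(p'/2,p-1)$. Proposition~\ref{PropTransfer} gives $n_p(G)\leq n$.\qed

\subsection{\texorpdfstring{Proof of Theorem~\ref{TheoConnected}\ref{ConnLower}}{Proof of Theorem 3.1(b)}}

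A nontrivial character maps $G$ onto the circle. By \ref{ConnUpper} and Lemma~\ref{LemmQuotient}, it is enough to show that $n_p(\mathbb T)>p'$. This belongs to the abelian theory (cf.\ \cite{MeistersSchmidt,Bourgain}), and we include a short proof. Assume that $n=n_p(\mathbb T)\leq p'$.

By Lemma~\ref{LemmClosed} and Baire's theorem, some $E_{n,M}$ contains a closed ball of $L^p_0(\mathbb T)$, of radius $r>0$, centered at a trigonometric polynomial $f_0$. Let $N$ be an integer larger than the degree of $f_0$. If $f\in L^p_0(\mathbb T)$ and $\norm f_p\leq r$, then $f_0+f(N\,\cdot)\in E_{n,M}$. Averaging a decomposition of this function over the subgroup of order $N$ removes $f_0$ and shows that $f\in E_{n,M}$. Thus, with $K=M/r$, every $f\in L^p_0(\mathbb T)$ has a decomposition \eqref{MainEq} with $\norm{g_j}_p\leq K\norm f_p$.

For $L\geq2$ and $k\in\mathbb Z^n$, let $\psi(k)=\max\bigl(0,1-\log(1+\abs k_\infty)/\log L\bigr)$. With $(\mathbf e_j)$ the standard basis of $\mathbb Z^n$, let $\varepsilon_L$ be the $\ell^{p'}$-norm of $\psi(\cdot+\mathbf e_j)-\psi$, which does not depend on $j$. Since $n\leq p'$,
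\[
\varepsilon_L^{p'}\leq\frac C{(\log L)^{p'}}\sum_{0\leq s\leq L}(1+s)^{n-1-p'}\leq C'(\log L)^{1-p'}.
\]
Fix $L$ so large that $4nK\varepsilon_L<1$. Let $I$ be an arc whose length $\eta>0$ satisfies $\eta\abs{\operatorname{supp}\psi}\leq1/2$, and decompose $f=\mathbf 1_I-\eta$ as above, noting that $\norm f_p\leq2\eta^{1/p}$. With the translations $a\in\mathbb T^n$ so obtained, define
\[
\varphi(x)=\max_{k\in\mathbb Z^n}\psi(k)\mathbf 1_I(x-k\cdot a).
\]
Then $\varphi=1$ on $I$ and $\int\varphi\leq1/2$, so $\int f\varphi\geq\eta/2$. Moreover,
\[
\abs{\varphi(x+a_j)-\varphi(x)}^{p'}\leq\sum_k\abs{\psi(k+\mathbf e_j)-\psi(k)}^{p'}\mathbf 1_I(x-k\cdot a),
\]
so that $\norm{\varphi(\cdot+a_j)-\varphi}_{p'}\leq\varepsilon_L\eta^{1/p'}$. We reach the contradiction
\[
\frac\eta2\leq\int f\varphi=\sum_{j=1}^n\int g_j\bigl(\varphi-\varphi(\cdot+a_j)\bigr)\leq2nK\varepsilon_L\eta<\frac\eta2,
\]
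which completes the proof of Theorem~\ref{TheoConnected}.\qed

\section{Random generating tuples of finite groups}
\label{SecFinite}

To handle $G/G^0$ we need an estimate for finite groups which depends neither on the group nor on the representation.

\begin{theo}
\label{TheoFinite}
There is an absolute constant $\gamma>0$ with the following property. Let $Q$ be a finite group, let $n\geq\max(7,d(Q))$, and let $\nu$ be the uniform measure on the set $\Omega$ of generating $n$-tuples of $Q$. Then
\[
h_{\nu,\rho}(t)\leq2t^{-\gamma}\qquad\text{for all $\rho\in\widehat Q_\ast$ and $t\geq1$.}
\]
\end{theo}

\begin{remk}
Poincar\'e inequalities classically give exponential tails for Lipschitz functions \cite{GromovMilman}, and matrix versions of this principle are known \cite{ABY}. The proof below follows this pattern for the matrix $\log\Delta_\rho(a)$. The Nielsen moves need not act transitively on $\Omega$, and Lemma~\ref{LemmOrbit} is what makes up for this.
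\end{remk}

We fix $Q$, $n$, and $\rho$, and write $\E$ for the average over $\Omega$.

\subsection{Nielsen moves}

A \emph{Nielsen move} with indices $(i,j)$, $i\neq j$, replaces the entry $a_i$ of a tuple by one of $a_ia_j$, $a_ia_j^{-1}$, $a_ja_i$, $a_j^{-1}a_i$, and keeps the other entries. The family $\Sigma$ of these $4n(n-1)$ moves consists of permutations of $\Omega$. They are induced by the standard symmetric generating set of the index-two subgroup $\mathrm{SAut}(F_n)$ of $\mathrm{Aut}(F_n)$, which acts on $\Omega$ viewed as the set of epimorphisms $F_n\to Q$.

Kaluba, Kielak, and Nowak \cite{KKN} proved, by a rigorous computer-assisted argument, that there is an absolute constant $c_0>0$ with the following property. For every $n\geq7$ and every unitary representation of $\mathrm{SAut}(F_n)$, the Laplacian $\frac12\sum_s(1-s)^\ast(1-s)$ of this generating set is at least $c_0n$ on the orthogonal complement of the fixed vectors. (Their Method~I gives a gap equal to a fixed multiple of $n-2$.) In particular, if $\xi$ is a function from $\Omega$ to a Hilbert space and $\overline\xi(a)$ is the average of $\xi$ over the orbit of $a$, then
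\begin{equation}
\label{EqPoincare}
c_0n\,\E\norm{\xi-\overline\xi}^2\leq\frac12\sum_{\sigma\in\Sigma}\E\norm{\xi\circ\sigma-\xi}^2.
\end{equation}

\begin{lemm}
\label{LemmOrbit}
Let $O\subset\Omega$ be an orbit and let $\E_O$ be the average over $O$. Then
\[
\E_O\bigl[\Delta_\rho(a_1)+\Delta_\rho(a_2)\bigr]\geq2.
\]
\end{lemm}

\begin{proof}
Simultaneous conjugation by $Q$ commutes with the Nielsen moves, so it permutes the orbits. If $a\in O$, the conjugate of $a$ by its own entry $a_j$ is obtained from $a$ by Nielsen moves. Hence the stabilizer of $O$ in $Q$ contains $a_1,\dotsc,a_n$ and is all of $Q$. By Schur's lemma, $\E_O\rho(a_j)$ is a scalar $r_j$.

Let $B_j(a)$ be the subgroup generated by the $a_i$ with $i\neq j$, and let $\Pi_j(a)$ be the projection onto its fixed vectors, that is, the average of $\rho$ over $B_j(a)$. The set $O$ is stable under right multiplication of $a_j$ by elements of $B_j(a)$. Therefore $\E_O\rho(a_j)=\E_O[\rho(a_j)\Pi_j(a)]$, and $\abs{r_j}\leq\E_O\tau(\Pi_j(a))$.

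The subgroups $B_1(a)$ and $B_2(a)$ together generate $Q$, and $\rho$ has no nonzero fixed vector. So the ranges of $\Pi_1(a)$ and $\Pi_2(a)$ intersect trivially, and $\tau(\Pi_1(a))+\tau(\Pi_2(a))\leq1$. Thus $\abs{r_1}+\abs{r_2}\leq1$, and the average in the statement equals $4-2\operatorname{Re}(r_1+r_2)\geq2$.
\end{proof}

\subsection{\texorpdfstring{Proof of Theorem~\ref{TheoFinite}}{Proof of Theorem 4.1}}

Write $\Delta=\Delta_\rho(a)$ and, for $t>0$, set
\[
R=(1+t\Delta)^{-1},\qquad\xi=R^{1/2},\qquad y(t)=\E\tau(R)=\E\norm\xi_\tau^2.
\]
Then $-y'(t)=\E\tau(\Delta R^2)\geq0$. Since $e^{-x}\leq(1+x)^{-1}$ for $x\geq0$, we have $h_{\nu,\rho}\leq y$, and it suffices to bound $y$.

We first estimate $\xi-\overline\xi$. Let $\sigma$ be a move with indices $(i,j)$ and put $\Theta_\sigma=\Delta_\rho(a_i)+2\Delta_\rho(a_j)$. For $x,x'\in Q$ one has $\Delta_\rho(x^{-1})=\Delta_\rho(x)$ and, by the triangle inequality, $\Delta_\rho(xx')\leq2\Delta_\rho(x)+2\Delta_\rho(x')$. Hence $\Delta\circ\sigma\leq\Delta+\Theta_\sigma$. As inversion reverses the order of positive definite matrices, $\widetilde R=(1+t\Delta+t\Theta_\sigma)^{-1}$ satisfies both $\widetilde R\leq R$ and $\widetilde R\leq R\circ\sigma$. By Lemma~\ref{LemmMatrix}\ref{MatPS} and the triangle inequality for the trace norm,
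\[
\norm{\xi\circ\sigma-\xi}_\tau^2\leq\tau\bigl(\abs{R\circ\sigma-R}\bigr)\leq\tau(R\circ\sigma-\widetilde R)+\tau(R-\widetilde R).
\]
Since $\sigma$ permutes $\Omega$, the last two terms have the same average. Lemma~\ref{LemmMatrix}\ref{MatResolvent} then gives
\[
\E\norm{\xi\circ\sigma-\xi}_\tau^2\leq2\,\E\tau(R-\widetilde R)\leq2t\,\E\tau(\Theta_\sigma R^2).
\]
Now $\sum_{\sigma\in\Sigma}\Theta_\sigma=12(n-1)\Delta$, so \eqref{EqPoincare} yields
\begin{equation}
\label{EqFluctuation}
\E\norm{\xi-\overline\xi}_\tau^2\leq-\frac{12}{c_0}\,ty'(t).
\end{equation}

Next we estimate $\overline\xi$. The operator $M=\Delta_\rho(a_1)+\Delta_\rho(a_2)$ satisfies $0\leq M\leq8$ and $M\leq\Delta$. In particular, $\norm{M^{1/2}\xi}_\tau^2\leq\tau(\Delta R)\leq1/t$. Since $\overline\xi$ is constant on each orbit, Lemma~\ref{LemmOrbit} gives
\begin{equation}
\label{EqMean}
2\,\E\norm{\overline\xi}_\tau^2\leq\E\norm{M^{1/2}\overline\xi}_\tau^2\leq\frac2t+16\,\E\norm{\xi-\overline\xi}_\tau^2.
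\end{equation}

Let $\gamma=\min(1/2,c_0/108)$. Combining \eqref{EqFluctuation} and \eqref{EqMean}, we get
\[
y(t)=\E\norm{\overline\xi}_\tau^2+\E\norm{\xi-\overline\xi}_\tau^2\leq\frac1t-\frac{108}{c_0}\,ty'(t)\leq\frac1t-\frac1\gamma\,ty'(t).
\]
This means that $(t^\gamma y(t))'\leq\gamma t^{\gamma-2}$. Integrating from $1$ and using $y(1)\leq1$, we conclude that $t^\gamma y(t)\leq1+\gamma/(1-\gamma)\leq2$ for $t\geq1$.\qed

\section{Automatic continuity of invariant forms}
\label{SecMain}

\subsection{Compact groups}

The two preceding sections combine to give our main result.

\begin{theo}
\label{TheoMain}
For a compact group $G$ and $p\in(1,\infty)$, the following are equivalent.
\begin{enumerate}
\item\label{MainForms} Every invariant linear form on $L^p(G)$ is continuous, and hence a multiple of the Haar integral.
\item\label{MainOps} Every linear map $L^p(G)\to L^p(G)$ commuting with left translations is continuous.
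\item\label{MainNumber} $n_p(G)<\infty$.
\item\label{MainGen} $G/G^0$ is topologically finitely generated.
\end{enumerate}
Moreover, there is an absolute constant $C$ such that
\begin{equation}
\label{EqBounds}
d(G)\leq n_p(G)\leq C\,(d(G)+1)\,p^\ast.
\end{equation}
\end{theo}

\begin{proof}
The lower bound in \eqref{EqBounds} is Lemma~\ref{LemmQuotient}. For the upper bound, assume that $d(G)<\infty$ and set
\[
n_0=\floor{2p^\ast}+1,\qquad n_1=\max(7,d(G)),\qquad k=\floor{p^\ast/\gamma}+1.
\]

By Theorem~\ref{TheoConnected}\ref{ConnUpper}, there is a probability measure $\nu_0$ on $(G^0)^{n_0}$ with exponent $n_0/2$, say with constant $C_0$. We regard it as a measure on $G^{n_0}$. Let $\rho\in\widehat G_\ast$ be nontrivial on $G^0$. Since $G^0$ is normal, the space of $G^0$-fixed vectors is $G$-invariant, hence zero. So the restriction of $\rho$ to $G^0$ is a sum of nontrivial irreducible representations, and $h_{\nu_0,\rho}$ is a convex combination of their heat traces. Thus
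\begin{equation}
\label{EqNuZero}
h_{\nu_0,\rho}(t)\leq C_0t^{-n_0/2}\qquad\text{for $t\geq1$, if $\rho\in\widehat G_\ast$ is nontrivial on $G^0$.}
\end{equation}

For each open normal subgroup $N$ of $G$, let $\nu_N$ be the Haar measure of $G^{n_1}$ conditioned on the tuple generating $G$ modulo $N$. It is central, and its image in $(G/N)^{n_1}$ is uniform on the generating tuples. Let $\nu_1$ be a weak-$\ast$ cluster point of the net $(\nu_N)$, ordered by reverse inclusion. It is a central probability measure. If $\rho\in\widehat G_\ast$ is trivial on $G^0$, then its kernel is open, because $G/G^0$ is profinite. Theorem~\ref{TheoFinite} bounds $h_{\nu_N,\rho}$ for all $N\subset\ker\rho$, and therefore
\begin{equation}
\label{EqNuOne}
h_{\nu_1,\rho}(t)\leq2t^{-\gamma}\qquad\text{for $t\geq1$, if $\rho\in\widehat G_\ast$ is trivial on $G^0$.}
\end{equation}

Let $\nu=\nu_0\otimes\nu_1^{\otimes k}$. By Lemma~\ref{LemmProduct}, $h_{\nu,\rho}\leq h_{\nu_0,\rho}\,h_{\nu_1,\rho}^k$ for every $\rho\in\widehat G_\ast$. All factors are at most $1$, so \eqref{EqNuZero} and \eqref{EqNuOne} show that $\nu$ has exponent $\min(n_0/2,k\gamma)>p^\ast$. Proposition~\ref{PropTransfer} gives $n_p(G)\leq n_0+kn_1$, which proves \eqref{EqBounds}.

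By \eqref{EqBounds}, \ref{MainNumber} and \ref{MainGen} are equivalent. By Proposition~\ref{PropBaire}, so are \ref{MainForms} and \ref{MainNumber}. Viewing a linear form as a map into the constant functions, we see that \ref{MainOps} implies \ref{MainForms}.

Finally, assume \ref{MainForms} and let $T$ be a linear map commuting with left translations. Let $(\rho_{kl})$ be the matrix of an irreducible representation in an orthonormal basis, and define
\[
\Lambda_{il}(f)=\sum_k\int_G\overline{\rho_{ki}}\;T(\rho_{kl}f).
\]
The identities
\[
\rho_{kl}\,\lambda(a)f=\sum_r\rho_{kr}(a)\,\lambda(a)(\rho_{rl}f),\qquad\sum_k\rho_{kr}(a)\overline{\rho_{ki}(ax)}=\overline{\rho_{ri}(x)}
\]
show that $\Lambda_{il}$ is invariant, hence continuous. By unitarity, $\int_G\overline{\rho_{ji}}\,Tf=\sum_l\Lambda_{il}(\overline{\rho_{jl}}f)$. Every Fourier coefficient of $Tf$ is thus a continuous function of $f$. So $T$ has a closed graph and is continuous.
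\end{proof}

\begin{expl}
\label{ExplNoGap}
Theorem~\ref{TheoMain} applies to all compact Lie groups, all compact connected groups, and the profinite completions of all finitely generated groups. Many of these have no spectral gap. For instance, if $G$ has infinitely many characters, then for every tuple $a$ the pigeonhole principle gives a nontrivial character which is arbitrarily close to $1$ at all the $a_j$. This is the case for $\mathrm U(2)$ and for the profinite completion of $F_2$. Similarly, any tuple in $\SU(2)^{\mathbb N}$ has two coordinate projections which are arbitrarily close. The identity matrix is then almost fixed in the irreducible representation $Y\mapsto x_iYx_j^{-1}$ on $2\times2$ matrices, where $i\neq j$ are these two coordinates.
\end{expl}

\subsection{Locally compact groups}

On a locally compact group, $L^p(G)$ is taken with respect to a left Haar measure.

\begin{coro}
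\label{CoroLC}
Let $G$ be a $\sigma$-compact locally compact group and $p\in(1,\infty)$. All invariant linear forms on $L^p(G)$ are continuous if and only if either $G$ is not amenable, or $G$ is compact and $G/G^0$ is topologically finitely generated.
\end{coro}

\begin{proof}
The compact case is Theorem~\ref{TheoMain}. If $G$ is not amenable, zero is the only invariant form on $L^p(G)$, by a theorem of Willis \cite{Willis}.

If $G$ is amenable and noncompact, there are discontinuous invariant forms \cite{Woodward,Saeki}. We recall the reason. The only continuous invariant form is zero, so in their absence every $f\in L^p(G)$ would be a finite sum of differences. Lemma~\ref{LemmClosed} remains true when the translations are restricted to a compact set. Baire's theorem would then give $n$, $M$, and a compact set $K$ such that \eqref{MainEq} is always solvable with $a_j\in K$ and $\norm{g_j}_p\leq M\norm f_p$. By duality, $\norm\varphi_{p'}\leq nM\sup_{a\in K}\norm{\varphi-\lambda(a)\varphi}_{p'}$ for all $\varphi\in L^{p'}(G)$. This contradicts Reiter's characterization of amenability.
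\end{proof}

\section{Conclusion and open problems}
\label{SecConclusion}

For $1<p<\infty$, automatic continuity of invariant forms on $L^p$ of a compact group does not depend on $p$, and its only obstruction is an unbounded number of generators in the finite continuous quotients (Theorem~\ref{TheoMain}). For $1<p\leq2$, no connected group needs more differences than the circle (Theorem~\ref{TheoConnected}). Two quantitative questions are not settled here.

\begin{enumerate}
\item \emph{What is the largest value of $n_p(G)$ over connected groups when $p>2$?}

We do not claim that the bound $\floor{2p}-1$ is optimal. Part of it is due to Lemma~\ref{LemmGradient}, which only gives the decay $t^{-1/p}$ in this range, and this loss can be avoided for abelian groups. We do not know whether $n_p(\mathbb T)$ stays bounded as $p\to\infty$.

\item \emph{Is $n_p(G)\leq C\,(d(G)+p^\ast)$ for an absolute constant $C$?}

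For fixed $p$, the dependence on $d(G)$ in \eqref{EqBounds} is optimal up to a constant. The product of $d(G)$ and $p^\ast$ appears because each factor $\nu_1$ uses a full generating tuple. A positive answer would follow from a version of Theorem~\ref{TheoFinite} with an exponent proportional to $n$ and a constant depending on $n$.
\end{enumerate}

\appendix

\section{Appendix}

\begin{lemm}
\label{LemmMatrix}
All matrices below are Hermitian.
\begin{enumerate}
\item\label{MatSecond} If $u\mapsto D(u)$ is of class $C^2$ and $t\geq0$, then
\[
\frac{d^2}{du^2}\Tr e^{-tD}\leq\Tr\bigl[\bigl(t^2(D')^2-tD''\bigr)e^{-tD}\bigr].
\]
\item\label{MatResolvent} If $Y$ is positive definite and $Z\geq0$, then $Y^{-1}-(Y+Z)^{-1}\leq Y^{-1}ZY^{-1}$.
\item\label{MatPS} If $Y,Z\geq0$, then $\norm{Y^{1/2}-Z^{1/2}}_\tau^2\leq\tau(\abs{Y-Z})$.
\end{enumerate}
\end{lemm}

\begin{proof}
The first derivative of $\Tr e^{-tD}$ is $-t\Tr(D'e^{-tD})$. By Duhamel's formula, the second one is
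\[
-t\Tr(D''e^{-tD})+t^2\int_0^1\Tr\bigl(D'e^{-stD}D'e^{-(1-s)tD}\bigr)\,ds.
\]
In an orthonormal basis in which $e^{-tD}$ is diagonal with entries $x_k$, the integrand is
\[
\sum_{k,l}\abs{D'_{kl}}^2x_k^sx_l^{1-s}\leq\sum_{k,l}\abs{D'_{kl}}^2\bigl(sx_k+(1-s)x_l\bigr)=\Tr\bigl((D')^2e^{-tD}\bigr).
\]
This proves \ref{MatSecond}. In \ref{MatResolvent}, the right-hand side minus the left-hand side is $Y^{-1}Z(Y+Z)^{-1}ZY^{-1}\geq0$. Part \ref{MatPS} is the Powers--St\o rmer inequality \cite[Lemma 4.1]{PowersStormer}.
\end{proof}

Gradient estimates of the following kind are known for random walks on graphs and groups (cf.\ \cite{Dungey}). We give the proof because we need a constant independent of the translations.

\begin{lemm}
\label{LemmGradient}
For $p\in(1,\infty)$ there is $C_p$ such that, for every compact group $G$, $a\in G^n$, $1\leq j\leq n$, $t>0$, and $f\in L^p(G)$,
\[
\norm{(1-\lambda(a_j^{-1}))e^{-t\Delta(a)}f}_p\leq C_p\,t^{-1/\max(p,2)}\norm f_p.
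\]
\end{lemm}

\begin{proof}
Write $\Delta=\Delta(a)$. For $p=2$, the square of the left-hand side is at most $\langle\Delta e^{-2t\Delta}f,f\rangle\leq t^{-1}\norm f_2^2$. On $L^\infty(G)$ the operator has norm at most $2$. Interpolation gives the result for $p\geq2$.

Let $p<2$. We use the uniform convexity inequality \cite{BCL}
\[
\Bigl\lVert\frac{u+v}2\Bigr\rVert_p^2+(p-1)\Bigl\lVert\frac{u-v}2\Bigr\rVert_p^2\leq\frac{\norm u_p^2+\norm v_p^2}2.
\]
If $\norm u_p=1$, it gives $\norm{(u+\lambda(a_j^{\pm1})u)/2}_p\leq1-\frac{p-1}8\norm{u-\lambda(a_j^{-1})u}_p^2$. The average of the $2n$ functions $(u+\lambda(a_j^{\pm1})u)/2$ is $u-\Delta u/(4n)$, whose norm is at least $1-\norm{\Delta u}_p/(4n)$. By homogeneity, every $u\in L^p(G)$ therefore satisfies
\begin{equation}
\label{EqMultiplicative}
\sum_{j=1}^n\norm{u-\lambda(a_j^{-1})u}_p^2\leq\frac2{p-1}\norm u_p\norm{\Delta u}_p.
\end{equation}
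By \eqref{EqWords}, $(e^{-t\Delta})_{t\geq0}$ is a symmetric Markov semigroup. Stein's theorem \cite[Chapter III, Section 2]{Stein} states that such a semigroup extends to an analytic family of contractions of $L^p$ on the sector $\abs{\arg t}<\frac\pi2(1-\abs{2/p-1})$. Cauchy's formula then gives $\norm{\Delta e^{-t\Delta}f}_p\leq C'_p\,t^{-1}\norm f_p$, with $C'_p$ depending only on $p$. It remains to apply \eqref{EqMultiplicative} to $u=e^{-t\Delta}f$.
\end{proof}

\end{document}
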